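\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsthm, cite}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\p{\partial} \def\ol{\overline} \def\O{\Omega} \def\lam{\lambda}
\def\eps{\varepsilon} \def\R{\mathbb{R}} \def\HH{\mathbb{H}}
\def\be{\begin{equation}} \def\ee{\end{equation}}

\title{Finite-time bubble towers and the classification of blow-up rates for the heat equation with a critical nonlinear boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies the blow-up rate of positive solutions to $u_t=\Delta u$ in a bounded domain $\O\subset\R^N$, with $\p u/\p n=u^{N/(N-2)}$ on $\Gamma_1\subseteq\p\O$ and no flux elsewhere. Let $N\ge5$, and suppose the problem is symmetric about the normal line at a point of $\Gamma_1$ with negative mean curvature. For every $k$, we construct a solution in which $k$ nested bubbles collapse at that point at a finite time $T^*$. Its maximum is asymptotic to an explicit multiple of $(T^*-t)^{-\frac{N-2}{2}(\frac{N-2}{N-4})^{k-1}}$. For $N\ge7$ and $\Gamma_1=\p\O$, we prove the converse in the axially symmetric class: every positive solution either blows up at the self-similar rate or forms one of these towers, with the same exponents and constants. This determines all blow-up rates in that class.
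\end{abstract}

\section{Introduction}
\subsection{Problem and Results}
Let $\O\subset\R^N$ be a bounded domain with $C^\infty$ boundary and exterior unit normal $n$. Let $\p\O$ be divided by a $C^1$ interface into relatively open sets $\Gamma_1\ne\emptyset$ and $\Gamma_2$, where $\Gamma_2$ may be empty. We consider
\be\label{Prob}
\left\{\begin{array}{lll}
u_t=\Delta u &\text{in}& \O\times(0,T^*),\\
\p_n u=u^q &\text{on}& \Gamma_1\times(0,T^*),\\
\p_n u=0 &\text{on}& \Gamma_2\times(0,T^*),\\
u(\cdot,0)=u_0 &\text{in}& \O,
\end{array}\right.\ee
with $q>1$, $u_0\in C^1(\ol\O)$, $u_0\ge0$ and $u_0\not\equiv0$. Yang and Zhou \cite{YZ16} proved that (\ref{Prob}) has a unique maximal classical solution with $\p_nu=\frac12u^q$ on the interface. It is positive for $t>0$, its lifespan $T^*$ is finite, and
\[M(t)=\max_{\ol\O\times[0,t]}u\to\infty\quad\text{as }t\to T^*.\]

For convex $\O$ and large $M_0=M(0)$, the same authors showed in \cite{YZ} that $T^*\ge cM_0^{-2(q-1)}$, and they pointed out the gap from their upper bound of order $M_0^{-(q-1)}$. Since any time can serve as the initial time, the underlying question is how the remaining lifespan $T^*-t$ is related to $M(t)$. The blow-up is of \emph{type I} if the order of that lower bound is attained, that is, if $M(t)\le C(T^*-t)^{-1/(2(q-1))}$. Otherwise it is of \emph{type II}. When $\Gamma_2=\emptyset$ and $q<N/(N-2)$, it is always of type I \cite{Qui}. This paper treats the critical exponent. From now on,
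\[N\ge5,\quad q=\frac N{N-2},\quad m=\frac{N-2}2,\quad \gamma=\frac{N-2}{N-4},\quad \kappa=\frac{(N-2)(N-4)}N,\quad c_N=2^{N-2}(N-3).\]
Thus $q=1+1/m$, and type I means $M(t)\le C(T^*-t)^{-m/2}$.

We write $x=(x',x_N)$. The boundary point under study is always moved to the origin, with $n(0)=-e_N$. We denote by $H$ the average of the principal curvatures at that point, with $H=1$ for the unit ball. The \emph{bubble} of scale $\lam>0$ is
\[U_\lam(x)=\frac{\big((N-2)\lam\big)^m}{|x+\lam e_N|^{N-2}}.\]
We say that $u$ \emph{forms a tower of height $k$} at $0$ if there are positive functions $\lam_1(t),\dots,\lam_k(t)$ such that, as $t\to T^*$, we have $\lam_1=o(\sqrt{T^*-t})$, $\lam_j=o(\lam_{j-1})$ for $j\ge2$, and
\be\label{tower}
\Big|u(x,t)-\sum_{j=1}^kU_{\lam_j(t)}(x)\Big|\le \frac{o(1)}{(|x|+\lam_k(t))^m}+\frac{C}{(T^*-t)^{m/2}}\ee
uniformly for $x\in\ol\O$ near $0$. The notation $f\sim g$ means $f/g\to1$. The two main results are as follows.

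\begin{theorem}\label{Thm1}
Let $N\ge5$. Assume that $\O$ and $\Gamma_1$ are invariant under $x'\mapsto-x'$, that $0\in\Gamma_1$, and that $H<0$. Then for every $k\ge1$ there exists a positive $u_0\in C^\infty(\ol\O)$, depending only on $|x'|$ and $x_N$, whose solution blows up only at $0$ and forms a tower of height $k$ there. As $t\to T^*$,
\be\label{rates}
\lam_j(t)\sim\frac{c_N}{|H|}\Big(\frac{\kappa H^2}{c_N}\,(T^*-t)\Big)^{\gamma^{j-1}},\qquad 1\le j\le k,\ee
and
\be\label{Mrate}
M(t)\sim\Big(\frac{(N-2)|H|}{c_N}\Big)^m\Big(\frac{\kappa H^2}{c_N}\,(T^*-t)\Big)^{-m\gamma^{k-1}}.\ee
\end{theorem}

A set or a function is \emph{axially symmetric} if it is invariant under all orthogonal transformations of $x'$. If $\O$ is axially symmetric, the $x_N$-axis meets $\p\O$ orthogonally in finitely many points, which we call the \emph{poles}.

\begin{theorem}\label{Thm2}
Let $N\ge7$ and $\Gamma_2=\emptyset$, and let $\O$ and $u_0$ be axially symmetric. Then $(T^*-t)^{m/2}u$ is bounded outside every neighborhood of the poles. At each pole, exactly one of the following holds.
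\begin{itemize}
\item[(i)] $(T^*-t)^{m/2}u$ is bounded near the pole.
\item[(ii)] $H<0$ at the pole, $u$ forms a tower of some finite height $k$ there, and (\ref{rates}) holds.
\end{itemize}
In particular, either the blow-up is of type I, or (\ref{Mrate}) holds for some pole and some $k\ge1$.
\end{theorem}

\begin{remark}
The theorems have the following consequences.
\begin{itemize}
\item[(1)] The possible rates: Theorem \ref{Thm2} assumes nothing about the size, energy or monotonicity of $u_0$, and by Theorem \ref{Thm1} every height in (ii) occurs. For example, in a spherical shell in $\R^7$ the type I exponent is $\frac54$. The type II exponents of axially symmetric positive solutions are exactly $\frac52,\frac{25}6,\frac{125}{18},\dots$.

\item[(2)] Relation between $T^*-t$ and $M(t)$: for a tower of height $k$, the remaining lifespan is of order $M(t)^{-(q-1)/\gamma^{k-1}}$. So in the domains of Theorem \ref{Thm1}, there is no $\theta>0$ such that all positive solutions satisfy $T^*-t\le C(u)M(t)^{-\theta}$. This holds however small $\Gamma_1$ is.
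\end{itemize}
\end{remark}

\subsection{Historical Works}
\subsubsection{Blow-up rates under nonlinear Neumann conditions}
Finite-time blow-up for nonlinear flux conditions goes back to Levine and Payne \cite{LP74}. For $\Gamma_2=\emptyset$, type I estimates were proved under additional hypotheses by Hu and Yin \cite{HY94} and by Hu \cite{Hu96}. Quittner \cite{Qui} covered all positive solutions in the whole subcritical range. For $\Gamma_2\ne\emptyset$, the lifespan was estimated in \cite{YZ16,YZ,YZ19}.

In a half space, Harada \cite{Har} constructed type II solutions for exponents above a threshold of Joseph--Lundgren type. At the critical exponent, type II solutions in a half space were constructed by Wei, Ye, Zeng and Zhang \cite{WYZZ} for $N=5$, and by Fang, Wei and Zheng \cite{FWZ} for $N=4$. In these two works, each blow-up point carries a single bubble.

\subsubsection{Bubble towers}
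For $u_t=\Delta u+|u|^{4/(N-2)}u$ with $N\ge7$, del Pino, Musso and Wei \cite{dPMW} constructed sign-changing towers that form in infinite time, and Kim and Merle \cite{KM} classified the radial dynamics. Several results exclude towers in finite time. See van der Hout \cite{vdH} and T.~Kim \cite{Kim} for the equivariant harmonic map flow, and \cite{Kim} for the radial heat equation in low dimensions. Wang and Wei \cite{WW} excluded type II blow-up for positive solutions of the latter equation when $N\ge7$.

Finite-time concentration of two bubbles is known for wave maps \cite{JK} and, in the form of a collision, for the Keller--Segel system \cite{CGMN}. To our knowledge, Theorem \ref{Thm1} with $k\ge2$ gives the first finite-time bubble towers for an energy-critical heat flow. Its mechanism has two precedents. Type II blow-up caused by the geometry of a domain appears in \cite{dPMW2}. Positive stationary towers, in which curvature balances the interaction of the bubbles, appear in \cite{MPV}.

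\subsection{Comparison}
\subsubsection{Methods}
The argument of \cite{YZ} follows the single quantity $M(t)$, and the constructions in \cite{WYZZ,FWZ} use inner--outer gluing. Here one pointwise estimate, Lemma \ref{Lemma, remainder}, reduces (\ref{Prob}) to a system of $2k$ ordinary differential equations with small errors. It does not presuppose any law for the scales, so it serves both for the construction and for the classification.

Several ideas are borrowed. Linear estimates are proved by blow-up and a Liouville theorem, as in \cite{DdPW,WYZZ}. Unstable directions are selected topologically, as in \cite{MZ97}. Modulation parameters are corrected by localized projections of the remainder, as in \cite{JL}. We also use the doubling argument of \cite{Hu96,PQS} and the weighted energy of Giga and Kohn \cite{GK}.

\subsubsection{Results}
The rates in \cite{WYZZ} come from one bubble placed on a background which is negative at the blow-up point and vanishes there to a prescribed order. The solutions here are positive, and their rate is determined by the number of bubbles and the curvature. Theorem \ref{Thm2} also shows that the list of rates is complete in its class. We know of no earlier classification of type II rates for nonlinear boundary conditions.

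\subsection{Future Works}
\begin{itemize}
\item Without symmetry the centers of the bubbles move, and a small bubble need not stay on top of a larger one. We do not know the set of rates in that case.
\item For $N=5,6$, a type I background acts on a bubble at least as strongly as the curvature does. We expect Theorem \ref{Thm2} to need further alternatives there. The dimensions $N=3,4$ are not treated here.
\end{itemize}

\subsection{Organization}
Section \ref{Sec, pre} collects facts about a single bubble. Section \ref{Sec, scales} explains the main idea and derives the equations for the scales. Theorems \ref{Thm1} and \ref{Thm2} are proved in Sections \ref{Sec, exist} and \ref{Sec, class}. The appendix contains the energy estimates used in Section \ref{Sec, class}.

\section{Preliminary results}\label{Sec, pre}
In the rest of the paper, $0\in\Gamma_1$, and $\O$, $\Gamma_1$ and $u$ are even in $x'$. In a small ball $B_{r_0}$, the boundary lies in $\Gamma_1$ and
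\[\O=\{x_N>\varphi(x')\},\qquad \varphi(x')=\tfrac12\Pi(x',x')+O(|x'|^4),\qquad \operatorname{tr}\Pi=(N-1)H.\]
Put $\HH=\{y_N>0\}$, $\Lambda=y\cdot\nabla+m$, $U=U_1$, $V=qU^{q-1}$, $Z_\lam=\p_\lam U_\lam$, and
\[Z=Z_1=mU\,\frac{|y|^2-1}{|y+e_N|^2}.\]
Since $N\ge5$, $Z$ belongs to $L^2(\HH)$, and $\|Z\|$ denotes its norm. For small $\lam$, the distance $|x+\lam e_N|$ is comparable to $|x|+\lam$ on $\ol\O$, and $|Z_\lam|\le CU_\lam/\lam$. We use three known facts.
\begin{itemize}
\item[(F1)] A nonnegative classical solution of $\Delta v=0$ in $\HH$, $\p_nv=v^q$ on $\p\HH$, which is even in $y'$, is $0$ or some $U_\lam$ \cite[Theorem 1.2]{LZ}.
\item[(F2)] A solution of $\Delta v=0$ in $\HH$, $\p_nv=Vv$ on $\p\HH$, which is even in $y'$ and is $O((1+|y|)^{-\alpha})$ for some $\alpha>0$, is a multiple of $Z$ \cite[Lemma 2.1]{Alm}.
\item[(F3)] Let $\mathcal L$ be $-\Delta$ on $L^2(\HH)$ with the condition $\p_nv=Vv$. It has exactly one negative eigenvalue $-\omega$. This eigenvalue is simple, with a smooth, positive, exponentially decaying eigenfunction $Y$ \cite[Section 2.1]{WYZZ}.
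\end{itemize}
As $V\to0$ at infinity, the essential spectrum of $\mathcal L$ is $[0,\infty)$. Hence $\mathcal L\ge0$ on $Y^\perp$. Also $\int_\HH YZ=0$, and $Y$ is axially symmetric. We extend $Y$ to a $C^2$ function on $\{y_N\ge-1/2\}$ which decays exponentially together with its derivatives.

The first lemma computes the effect of the curvature on one bubble.

\begin{lemma}\label{Lemma, bubble}
Let $F_\lam=\p_nU_\lam-U_\lam^q$ on $\p\O$ and $g(y')=m(N-2)^m\,\Pi(y',y')(1+|y'|^2)^{-N/2}$. For small $\lam$ and $x=\lam y\in\p\O\cap B_{r_0}$,
\[|F_\lam|\le CU_\lam,\qquad |\lam^mF_\lam(x)+g(y')|\le C\lam.\]
If $\Pi=0$, then $|F_\lam|\le C|x|^2U_\lam$. Moreover,
\be\label{integrals}
\int_{\p\HH}gZ=\kappa H\|Z\|^2,\qquad (N-2)^m\int_{\p\HH}VZ=\kappa c_N\|Z\|^2.\ee
\end{lemma}
\begin{proof}
Differentiation gives
\[F_\lam=-(N-2)U_\lam\,\frac{(x+\lam e_N)\cdot n+\lam}{|x+\lam e_N|^2}.\]
The numerator equals $\frac12\Pi(x',x')+O(|x|^4+\lam|\nabla\varphi|^2)$, and the denominator equals $(|x'|^2+\lam^2)(1+O(|x|))$. This proves the pointwise bounds.

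Let $b=m^2(N-2)^{2m}$ and
\[J_s=\int_{\R^{N-1}}(1+|y'|^2)^{-s}dy'=\pi^{\frac{N-1}2}\,\frac{\Gamma(s-\frac{N-1}2)}{\Gamma(s)}.\]
Then $J_{N-1}=\frac{N-3}{2(N-2)}J_{N-2}$ and $J_N=\frac12J_{N-1}$. Integrating over horizontal planes,
\[\|Z\|^2=b\Big(\frac{J_{N-2}}{N-4}-\frac{4J_{N-1}}{N-3}+\frac{4J_N}{N-2}\Big)=\frac{bJ_{N-2}}{\kappa(N-2)}.\]
Averaging $\Pi$ over spheres,
\[\int_{\p\HH}gZ=bH(J_{N-2}-3J_{N-1}+2J_N)=\frac{bHJ_{N-2}}{N-2}.\]
Finally, $\int_{\p\HH}VZ=\p_\lam\int_{\p\HH}U_\lam^q\big|_{\lam=1}=m\int_{\p\HH}U^q$, so $(N-2)^m\int_{\p\HH}VZ=2bJ_{N/2}$. The duplication formula gives $2(N-2)J_{N/2}=c_NJ_{N-2}$.
\end{proof}

The second result is a linear Liouville theorem.

\begin{lemma}\label{Lemma, Liouville}
Let $0<\alpha\le1$ and $\alpha\le\alpha'<N-2$. Let $\psi$ be continuous on $(\ol\HH\setminus\{0\})\times(-\infty,0]$ and even in $y'$, with $|\psi|\le C(|y|^{-\alpha}+|y|^{-\alpha'})$. Assume one of the following, where the equations hold weakly away from $y=0$.
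\begin{itemize}
\item[(a)] $\psi_\tau=\Delta\psi$ and $\p_n\psi=0$.
\item[(b)] $\psi_\tau=\Delta\psi-b(\tau)Z$ with $b\in L^\infty$, and $\p_n\psi=V\psi$. In addition, $\int\psi Y=\int\psi\zeta=0$ for all $\tau$, where $\zeta\in C_c^\infty(\HH)$ satisfies $\int\zeta Z=1$.
\end{itemize}
Then $\psi\equiv0$.
\end{lemma}
\begin{proof}
Cutting off test functions radially at $|y|=\rho$ produces errors $O(\rho^{N-2-\alpha'})$. So the even reflection of $\psi$ solves its equation across $y=0$ in the sense of distributions. The single-layer potential of $V\psi$ gains one power of $|y|$, so a finite iteration shows that $\psi$ is bounded. Thus $|\psi|\le C(1+|y|)^{-\alpha}$. In case (a), $\psi(\tau)=e^{s\Delta}\psi(\tau-s)\to0$ as $s\to\infty$.

In case (b), $\tilde\psi=\psi+Z\int_{\tau_0}^\tau b$ solves the heat equation with $\p_n\tilde\psi=V\tilde\psi$. On the backward cylinder of radius $(1+|y|)/2$ with vertex $(y,\tau_0)$, it is $O((1+|y|)^{-\alpha})$, because $N-4\ge\alpha$. Let $v=\Delta\psi=\tilde\psi_\tau$, which does not depend on $\tau_0$. Scaled Schauder estimates give
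\[|\nabla\psi|\le C(1+|y|)^{-\alpha-1},\qquad |\p_\tau^i\nabla^lv|\le C_{i,l}(1+|y|)^{-\alpha-2-2i-l}.\]
Hence $z=\p_\tau^Nv$ is bounded in $H^2(\HH)$, is orthogonal to $Y$, and solves $z_\tau=-\mathcal Lz$. Therefore
\[\|z_\tau(\tau)\|=\|\mathcal Le^{-s\mathcal L}z(\tau-s)\|\le C/s\quad\text{for all }s>0.\]
So $v$ is a polynomial in $\tau$. Being bounded, it is independent of $\tau$, and (F2) gives $v=cZ$. Green's formula on $\HH\cap B_\rho$ yields $c\int_{\HH\cap B_\rho}Z^2=O(\rho^{-\alpha})$, so $c=0$. By (F2) again, $\psi(\cdot,\tau)$ is a multiple of $Z$. It vanishes because $\int\psi\zeta=0$.
\end{proof}

We shall also need barriers. For $|\sigma|<m$, let
\[h_\sigma(x)=|x|^{\sigma-m}\big(1-\eta_\sigma x_N/|x|\big),\]
where $\eta_\sigma\in(0,\frac12)$ is small. Since $-\Delta|x|^{\sigma-m}=(m^2-\sigma^2)|x|^{\sigma-m-2}$, we have
\be\label{barrier}
-\Delta h_\sigma\ge c\,h_\sigma/|x|^2\quad\text{for }x\ne0,\qquad \p_nh_\sigma\ge c\,h_\sigma/|x|\quad\text{on }\p\HH\text{, and on }\p\O\text{ near }0.\ee
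The last preliminary result is a standard regularity criterion.

\begin{lemma}\label{Lemma, small}
There exist $\delta_*,C>0$ with the following property. Let $u\ge0$ be a classical solution in $(\ol\O\cap B_\rho)\times[t-\rho^2,t]$, where $\rho\le r_0$. If $|x|^mu\le\delta_*$ there, then $u\le C\rho^{-m}$ in $(\ol\O\cap B_{\rho/2})\times[t-\rho^2/4,t]$. The same holds in $\HH$.
\end{lemma}
\begin{proof}
Scale to $\rho=1$. Then $u$ is bounded in $L^2$, and the Robin coefficient satisfies $u^{q-1}\le\delta_*^{1/m}/|x|$. Recall the trace Hardy inequality $\int_{\p\O}f^2/|x|\le C\int_\O|\nabla f|^2$ for $f$ supported in $B_1$. If $\delta_*$ is small, it absorbs the boundary term in any prescribed finite number of steps of Moser's iteration. This bounds $u^{q-1}$ locally in $L^p$ of the lateral boundary for some $p>N+1$. The usual local boundedness estimate then applies.
\end{proof}

\section{The motion of the scales}\label{Sec, scales}
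\subsection{Main idea}
Suppose $u\approx\sum_jU_{\lam_j}$ with $\lam_1\gg\dots\gg\lam_k$, and put
\[p_1=0,\qquad p_j=\lam_j^{m-1}/\lam_{j-1}^m\quad(j\ge2).\]
The $j$-th bubble feels the curvature, and it sees the next larger bubble as a constant background. By (\ref{integrals}), one expects
\[\dot\lam_j\approx\kappa(H+c_Np_j).\]
If $H<0$, the largest bubble shrinks at constant speed. Each smaller bubble has to stay at the unstable balance $c_Np_j=|H|$, and this gives (\ref{rates}). Each bubble also has the unstable direction $Y$. We will show that these unstable quantities control the whole remainder. The construction keeps them bounded by a choice of the initial data. The classification shows that, if they were ever too large, the tower would break up before $T^*$.

We now fix the notation. The height $k$ is fixed, and constants may depend on $N,\O,\Gamma_1,k$. Given scales $\lam_j(t)$, put
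\[S=\sum_jU_{\lam_j},\qquad \phi=u-S,\qquad \phi_j(y,t)=\lam_j^m\phi(\lam_jy,t),\qquad r=\max\{|x|,\lam_k(t)\}.\]
Then, in $\O$ and on $\Gamma_1$ respectively,
\be\label{phi eq}
\phi_t-\Delta\phi=-\sum_j\dot\lam_jZ_{\lam_j},\qquad \p_n\phi=(S+\phi)^q-S^q+\mathcal E,\ee
where $\mathcal E=S^q-\sum_jU_{\lam_j}^q-\sum_jF_{\lam_j}$.

Fix $\zeta\in C_c^\infty(\HH\cap\{1<|y|<2\})$ with $\int\zeta Z=1$. We impose
\be\label{orth}
\int\phi_j\zeta\,dy=0,\qquad 1\le j\le k.\ee
Suppose the ratios $\lam_j/\lam_{j-1}$ are small and each $\phi_j$ is small on the support of $\zeta$. Then the Jacobian of these integrals with respect to $(\log\lam_l)_l$ is close to minus the identity. So (\ref{orth}) can be achieved by a small relative change of the scales. The new scales are locally unique, continuous in $u$, and $C^1$ in time.

We call the decomposition \emph{$\delta$-admissible with radius $\varrho(t)$} if $\varrho$ is continuous, (\ref{orth}) holds, and
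\[\varrho\le\delta,\qquad\lam_1\le\delta\varrho,\qquad \lam_j\le\delta\lam_{j-1}\ \ (j\ge2),\qquad r^m|\phi|\le\delta\ \text{ for }|x|\le\varrho.\]
Let $\nu$ be the integer in $[m-2,m-1)$. Thus $\nu=0$ for $N=5,6$, and $\nu\ge1$ for $N\ge7$. The remainder will be measured by the weight
\[W(r,t)=r\,\Theta^\nu,\qquad \Theta(r,t)=\min_j\max\{r/\lam_j,\ \lam_j/r\}.\]
Put $\alpha=m-1-\nu\in(0,1]$ and $\alpha'=m-1+\nu<N-4$. To cover flat boundary points, set $\iota=1$ if $\Pi=0$ and $N\ge7$, and $\iota=0$ otherwise.

Let $R=\log(1/\delta)$. Let $0\le\chi\le1$ be a radial cutoff supported in $\{1/R\le|y|\le R\}$ and equal to $1$ on $\{2/R\le|y|\le R/2\}$, with $|y||\nabla\chi|+|y|^2|\nabla^2\chi|\le C$. With integrals over $\O/\lam_j$, define
\[\ell_j=\lam_j\Big(1+\|Z\|^{-2}\int\phi_jZ\chi\Big),\qquad \beta_j=\frac1{\lam_j}\int\phi_jY\chi,\qquad P_1=0,\qquad P_j=\frac{\ell_j^{m-1}}{\ell_{j-1}^m}.\]
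We normalize $Y$ so that $|\int_{\p\HH}gY|\le\omega/8$ and $(N-2)^m\int_{\p\HH}VY\le\omega/8$. The symbol $o_\delta(1)$ denotes a quantity which tends to $0$ with $\delta$, uniformly over all solutions. Admissibility implies
\be\label{close}
\ell_j=\lam_j(1+o_\delta(1)),\qquad P_j=p_j(1+o_\delta(1)),\qquad \lam_j(P_j+|\beta_j|)=o_\delta(1).\ee

\subsection{The reduced equations}
\begin{lemma}\label{Lemma, ODE}
Let the decomposition be $\delta$-admissible with $\delta$ small. Suppose that at time $t$, for some number $A\ge\lam_1^\iota$, we have $p_j\le A$ for all $j$ and $r^m|\phi|\le AW$ for $|x|\le\varrho$. Then at that time $|\dot\lam_j|\le CA$, and
\begin{align}
\dot\ell_j&=\kappa(H+c_NP_j)+o_\delta(1)A,\label{law l}\\
\ell_j\dot P_j/P_j&=(m-1)\kappa(H+c_NP_j)+o_\delta(1)A\qquad(j\ge2),\label{law P}\\
|\lam_j^2\dot\beta_j-\omega\beta_j|&\le\tfrac\omega8(1-\iota+p_j)+o_\delta(1)A.\label{law b}
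\end{align}
\end{lemma}
\begin{proof}
Fix $j$ and put $\psi=\phi_j/\lam_j$. By (\ref{phi eq}),
\be\label{scaled eq}
\lam_j\p_t\phi_j=\Delta\psi-\sum_l\dot\lam_lZ_{\lam_l/\lam_j}+\dot\lam_j\Lambda\phi_j.\ee
We work in the region $1/R\le|y|\le R$ and write $\epsilon$ for any quantity bounded by $CR^C\delta^c$. There $\phi_j=\epsilon$, and $Z_{\lam_l/\lam_j}=\epsilon$ for $l\ne j$ because $m>1$. The boundary of $\O/\lam_j$ is $\epsilon$-close to $\p\HH$ in $C^1$. The hypothesis gives
\be\label{psi bd}
|\psi|\le A(|y|^{-\alpha}+|y|^{-\alpha'}).\ee
Testing (\ref{scaled eq}) with $\zeta$ and using (\ref{orth}), we get $|\dot\lam_j|\le CA+\epsilon\max_l|\dot\lam_l|$. Hence $|\dot\lam_j|\le CA$ for all $j$.

Next we expand the boundary condition. For $l>j$,
\[U_{\lam_l/\lam_j}\le CR^C(\lam_{j+1}/\lam_j)^m=CR^Cp_{j+1}\lam_{j+1}=\epsilon A\lam_j.\]
The larger bubbles contribute $\sum_{l<j}U_{\lam_l/\lam_j}=(N-2)^mp_j\lam_j(1+\epsilon)$. Both contributions are also of size $\epsilon$. Taylor's formula and Lemma \ref{Lemma, bubble} therefore give
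\[\p_n\psi=V\psi+g+(N-2)^mp_jV+\epsilon A.\]
For the curvature errors, we used $A\ge1$ when $\iota=0$. When $\iota=1$, we have $g=0$, and these errors are $O(R^C\lam_j^2)=\epsilon A$.

Now test (\ref{scaled eq}) with $X\chi$, where $X=Z$ or $X=Y$, and apply Green's formula. On the boundary, $\p_n(X\chi)=VX\chi+\epsilon$. By (\ref{psi bd}), the interior terms containing derivatives of $\chi$ are at most $CA(R^{-\alpha}+R^{\alpha'+2-N})$. After an integration by parts, the term with $\Lambda\phi_j$ is $\epsilon A$. Hence
\[\lam_j\frac d{dt}\int\phi_jX\chi=\int\psi\chi\,\Delta X-\dot\lam_j\int_\HH ZX+\int_{\p\HH}\big(g+(N-2)^mp_jV\big)X+o_\delta(1)A.\]
Note also that $\dot\lam_j\int\phi_jX\chi=\epsilon A$. For $X=Z$, (\ref{integrals}) and (\ref{close}) give (\ref{law l}). For $X=Y$, the relations $\Delta Y=\omega Y$ in $\HH$ and $\int_\HH ZY=0$ give (\ref{law b}). Finally,
\[\ell_j\dot P_j/P_j=(m-1)\dot\ell_j-m(\ell_j/\ell_{j-1})\dot\ell_{j-1},\]
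and the last term is $O(\delta A)$. This proves (\ref{law P}).
\end{proof}

Green's formula expresses $\dot\lam_j$, $\dot\ell_j$ and $\dot\beta_j$ through the values of $u$ alone. So these parameters are $C^1$ up to $t=0$, even if $u_0$ is not compatible with the boundary condition.

\subsection{Estimate of the remainder}
The next lemma is the key estimate of the paper.

\begin{lemma}\label{Lemma, remainder}
There exist $K\ge1$ and $\delta_0>0$ with the following property. Let the decomposition be $\delta$-admissible on $[t_0,t_1]$ with $\delta\le\delta_0$. Let $A(t)=a\lam_1(t)^\iota$ with a constant $a\ge1$. Assume that on $[t_0,t_1]$,
\[p_j\le A,\qquad|\beta_j|\le A,\qquad AW(\varrho(t),t)\ge\delta,\]
and that $r^m|\phi|\le AW$ for $|x|\le\varrho$ at time $t_0$. Then $r^m|\phi|\le KAW$ for $|x|\le\varrho$ and $t\in[t_0,t_1]$.
\end{lemma}
\begin{proof}
{\bf Step 1: the source.} We claim that
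\be\label{source}
r^{m+1}|\mathcal E|\le CAW\quad\text{on }\p\O\cap B_{r_0}.\ee
The quantity $r^mU_{\lam_l}$ is comparable to $\max\{r/\lam_l,\lam_l/r\}^{-m}$. So Lemma \ref{Lemma, bubble} gives $r^{m+1}|F_{\lam_l}|\le Cr\lam_1^\iota$. Let $j$ realize the minimum in $\Theta$. Then $\lam_{j+1}\le r^2/\lam_j$, so
\[\Big(\frac r{\lam_{j-1}}\Big)^m=p_j\,r\Big(\frac r{\lam_j}\Big)^{m-1},\qquad \Big(\frac{\lam_{j+1}}r\Big)^m\le p_{j+1}\,r\Big(\frac{\lam_j}r\Big)^{m-1},\]
whenever these neighboring scales exist. Both expressions are at most $Ar\Theta^{m-1}$. Thus
\[0\le r^{m+1}\Big(S^q-\sum_lU_{\lam_l}^q\Big)\le C\Theta^{-1}\sum_{l\ne j}r^mU_{\lam_l}\le CAr\Theta^{m-2}.\]
This proves (\ref{source}), since $\nu\ge m-2$.

{\bf Step 2: rescaling.} Suppose the lemma fails. Then there are examples with $\delta_i\to0$ in which the maximum of $r^m|\phi|/(AW)$ over $|x|\le\varrho$ reaches a value $K_i\to\infty$. Let $t_i$ be the first time this happens, let $x_i$ be a maximum point, and let $r_i=r(x_i,t_i)$. After passing to a subsequence, there are two cases.
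\begin{itemize}
\item[(a)] $\Theta(r_i,t_i)\to\infty$. We put $\mu_i=r_i$.
\item[(b)] $r_i$ is comparable to $\lam_j(t_i)$ for one fixed $j$. We put $\mu_i=\lam_j(t_i)$.
\end{itemize}
In both cases $\mu_i\to0$. Admissibility gives $D_i:=K_iA(t_i)W(\mu_i,t_i)\le C\delta_i$. Define
\[\psi_i(y,\tau)=D_i^{-1}\mu_i^m\phi(\mu_iy,t_i+\mu_i^2\tau),\qquad \tau_i:=\frac{t_0-t_i}{\mu_i^2}\le\tau\le0.\]

{\bf Step 3: the weight is frozen in time.} By Lemma \ref{Lemma, ODE}, $|\dot\lam_l|\le CK_iA$ on $[t_0,t_i]$. Fix $L>1$ and consider $\max\{\tau_i,-L\}\le\tau\le0$.

If $\iota=1$, then $\nu\ge1$ and $W(r,t)\ge r^2/\lam_1$. In that case $\log A$ varies by at most $CLK_ia\mu_i^2\le CLD_i\to0$. So $A(t)/A(t_i)\to1$ for either value of $\iota$. Consequently,
\[\frac{|\lam_l(t)-\lam_l(t_i)|}{\mu_i}\le CLK_iA(t_i)\mu_i=CLD_i\,\Theta(\mu_i,t_i)^{-\nu}\to0.\]
As a function of the scales, $1/\Theta(r,t)$ is Lipschitz with constant $1/r$. So if $\nu\ge1$, then $\Theta(r,t)/\Theta(r,t_i)\to1$ uniformly for $s=r/\mu_i\in[1/L,L]$. If $\nu=0$, then $W$ does not involve $\Theta$. In both cases,
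\be\label{frozen}
K_iA(t)W(r,t)\le(1+o(1))\,D_i\,s\max\{s,1/s\}^\nu.\ee
In particular $AW<\delta_i$ at these points for large $i$. They therefore lie in $\{|x|<\varrho\}$, because $W$ increases for $r\ge\lam_1$. It follows that
\[\limsup_{i\to\infty}|\psi_i|\le|y|^{-\alpha}+|y|^{-\alpha'}\]
locally uniformly for $y\ne0$. In case (b) with $j=k$, the $\psi_i$ are bounded near $y=0$ as well. In all other cases, $|x_i|=r_i$ is comparable to $\mu_i$.

{\bf Step 4: the limit.} By (\ref{phi eq}), (\ref{source}) and (\ref{frozen}), on the sets just described,
\[\p_\tau\psi_i-\Delta\psi_i=-\sum_l\frac{\mu_i\dot\lam_l}{D_i}\,Z_{\lam_l/\mu_i},\qquad \p_n\psi_i=V_i\psi_i+O(K_i^{-1}).\]
Here $V_i\to0$ in case (a) and $V_i\to V$ in case (b), because $D_i\to0$. The coefficients $\mu_i\dot\lam_l/D_i$ are bounded. The functions $Z_{\lam_l/\mu_i}$ tend to $0$, except that $Z_{\lam_j/\mu_i}\to Z$ in case (b).

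If $\tau_i$ stays bounded, then $\psi_i(\cdot,\tau_i)=O(K_i^{-1})$ locally. Parabolic estimates then give $|\psi_i|\le o(1)+C(\tau-\tau_i)^c$ locally. Since $|\psi_i(x_i/\mu_i,0)|\ge c$, the numbers $\tau_i$ stay away from $0$. By local H\"older estimates, a subsequence of $\psi_i$ converges to some $\psi\not\equiv0$. If $\tau_i$ has a finite limit, $\psi$ vanishes at that time, and we extend it by zero to earlier times.

In case (b), (\ref{orth}) gives $\int\psi\zeta=0$. Moreover, $D_i^{-1}|\int\phi_jY\chi|\le A\lam_j/D_i\to0$. Using (\ref{psi bd}) with $K_iA$ in place of $A$ to apply dominated convergence, we get $\int\psi Y=0$. In both cases $\psi$ contradicts Lemma \ref{Lemma, Liouville}.
\end{proof}

\subsection{The exact rates}
\begin{lemma}\label{Lemma, rates}
Let $H\ne0$, and let $u$ form a tower whose scales satisfy (\ref{orth}). Suppose there is a constant $A\ge1$ such that, for each fixed $L$ and all $t$ close to $T^*$, we have $p_j\le A$ and $r^m|\phi|\le AW$ for $|x|\le L\lam_1$. Then $H<0$ and (\ref{rates}) holds.
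\end{lemma}
\begin{proof}
By (\ref{tower}), for every $\delta$ the decomposition is $\delta$-admissible near $T^*$ with radius $\lam_1/\delta$. Given a small $\eta>0$, choose $\delta$ so that the errors in (\ref{law l}) and (\ref{law P}) are at most $\kappa\eta/2$, and those in (\ref{close}) are at most $\eta$.

We have $\ell_1>0$, $\ell_1\to0$ and $|\dot\ell_1-\kappa H|\le\kappa\eta$. Hence $H<0$, and letting $\eta\to0$ gives $\lam_1\sim\kappa|H|(T^*-t)$.

Now let $j\ge2$. Suppose $c_NP_j\ge|H|+2\eta$ at some time close to $T^*$. By (\ref{law P}) and $m-1\ge1/2$, this persists, and $\dot P_j/P_j\ge c/\ell_j\ge c/(T^*-t)$. This contradicts the boundedness of $P_j$. Suppose instead that $c_NP_j\le|H|-2\eta$ at such a time. This also persists, and (\ref{law l}) gives $\dot\ell_j\le-\kappa\eta$. Then $\ell_j\ge\kappa\eta(T^*-t)$, which contradicts $\lam_j=o(\lam_1)$.

Therefore $p_j\to|H|/c_N$. Equivalently, $|H|\lam_j/c_N\sim(|H|\lam_{j-1}/c_N)^\gamma$, and (\ref{rates}) follows by induction.
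\end{proof}

\section{Construction of the towers}\label{Sec, exist}
\begin{proof}[{\bf Proof of Theorem \ref{Thm1}}]
Here $\iota=0$. We first fix a small $\delta$ and then a much smaller $\eps>0$.

{\bf Step 1: initial data.} Put $p_*=|H|/c_N$, $A_1=1+4p_*$, and
\[\mathcal B=[-A_1,A_1]^k\times[p_*/2,\,2p_*]^{k-1}.\]
Choose an axially symmetric $\upsilon\in C_c^\infty(\HH\cap\{2<|y|<3\})$ with $\int\upsilon Y=1$ and $\int\upsilon Z=0$. This is possible because $Z$ is harmonic while $\Delta Y>0$. For $\xi=(b_1,\dots,b_k,\pi_2,\dots,\pi_k)\in\mathcal B$, define the initial scales by $\lam_1=\eps$ and $p_j=\pi_j$, and let
\[u_0=\sum_{j=1}^k\Big(U_{\lam_j}+b_j\lam_j^{1-m}\upsilon(x/\lam_j)\Big).\]
For small $\eps$, this function is smooth and positive on $\ol\O$ and satisfies (\ref{orth}). At $t=0$ we have $\ell_j=\lam_j$, and the vector $\Xi(t)=(\beta_1,\dots,\beta_k,P_2,\dots,P_k)$ equals $\xi$. The solution is even in $x'$ by uniqueness.

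Let $t_\xi$ be the supremum of the times $t<T^*$ such that the scales determined by (\ref{orth}) continue to $[0,t]$ and satisfy there
\be\label{bootstrap}
r^m|\phi|\le\delta\ \text{ on }\ol\O,\qquad \lam_1\le2\eps,\qquad \Xi\in\mathcal B.\ee

{\bf Step 2: the inner region.} For $t<t_\xi$ we have $\lam_j/\lam_{j-1}\le C\eps^{1/(m-1)}$. So the decomposition is $\delta$-admissible with radius $\delta$. Lemma \ref{Lemma, remainder} applies with a constant $A$ independent of $\delta$ and $\eps$, and gives
\be\label{inner}
r^m|\phi|\le KAW\quad\text{for }|x|\le\delta.\ee
Thus Lemma \ref{Lemma, ODE} applies, and its errors are as small as we wish if $\delta$ is small. In particular $\dot\ell_1\le-\kappa|H|/2$, so
\[\lam_1\le\tfrac32\eps,\qquad t_\xi\le C\eps.\]
If $\nu\ge1$ and $\lam_j\le r\le\lam_{j-1}$, then
\[W\le\lam_j(\lam_{j-1}/\lam_j)^{(1+\nu)/2}\le\lam_j(\lam_{j-1}/\lam_j)^{m/2}=(\lam_j/p_j)^{1/2}.\]
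If $\nu=0$, then $W=r$. In either case, (\ref{inner}) yields
\be\label{inner2}
r^m|\phi|\le C_\delta\sqrt{\lam_1}\quad\text{for }|x|\le\lam_1/\delta.\ee

{\bf Step 3: the outer region.} For $r=|x|\ge\lam_1/\delta$, we have $r^m(S+|\phi|)\le2\delta$. Also $S^q-\sum U_{\lam_j}^q\le C\lam_1r^{-m-1}$, since $(\lam_j/\lam_1)^m\le C\lam_1$ for $j\ge2$. So (\ref{phi eq}), Lemma \ref{Lemma, bubble} and $m\ge3/2$ give
\[|\phi_t-\Delta\phi|\le C\sqrt\eps\,r^{-m-3/2},\qquad |\p_n\phi|\le C\delta^{1/m}|\phi|/r+C\sqrt\eps\,r^{-m-1/2}\ \text{ on }\p\O\cap B_{r_0}.\]
On the rest of $\p\O$, including the interface, $|\p_n\phi|\le C$. We may assume that (\ref{barrier}) holds for $h_{1/2}$ on $\p\O\cap B_{r_0}$.

Let $d\ge0$ be a smooth function on $\ol\O$ which equals $\operatorname{dist}(\cdot,\p\O)$ near $\p\O$. Define
\[\ol\phi=\eps^{1/4}h_{1/2}+C_1\big(\sqrt\eps\,e^{-d/\sqrt\eps}+C_2t/\sqrt\eps\big).\]
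For large $C_2$, the bracket is a supersolution of the heat equation. Its normal derivative is $1$, and its size is $O(\sqrt\eps)$. So $\ol\phi\le2\eps^{1/4}r^{1/2-m}$ for small $\eps$.

In the outer region, $\phi=0$ at $t=0$. On $|x|=\lam_1/\delta$, (\ref{inner}) gives $|\phi|\le C_\delta r^{1-m}<\ol\phi$. Suppose $|\phi|=\ol\phi$ at some point for the first time. If the point is interior, then (\ref{barrier}) gives $(\p_t-\Delta)\ol\phi>|\phi_t-\Delta\phi|$ there. If it lies on $\p\O$, then $\p_n\ol\phi>|\p_n\phi|$, provided $\delta$ is small and $C_1$ is large. Neither is possible at a first contact. Hence
\be\label{outer}
r^m|\phi|\le2\eps^{1/4}|x|^{1/2}\quad\text{for }|x|\ge\lam_1/\delta.\ee
By (\ref{inner2}) and (\ref{outer}), $r^m|\phi|\le\delta/2$ on $\ol\O$ when $\eps$ is small.

{\bf Step 4: choice of $\xi$.} Suppose $t_\xi<T^*$ for every $\xi\in\mathcal B$. The scales are Lipschitz, and they are bounded below because $u$ is bounded up to $t_\xi$. So they continue beyond $t_\xi$. The first two inequalities in (\ref{bootstrap}) are strict, hence $\Xi(t_\xi)\in\p\mathcal B$.

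Every face of $\mathcal B$ is crossed strictly outward. Indeed, if $|\beta_j|=A_1$, then (\ref{law b}) gives $\beta_j\dot\beta_j>0$. By (\ref{law P}), $\dot P_j>0$ if $P_j=2p_*$, and $\dot P_j<0$ if $P_j=p_*/2$.

On compact subintervals of $[0,T^*)$, the solution depends continuously on $u_0$ in $C(\ol\O)$, by the representation formula in \cite{YZ19} and Gronwall's inequality. Therefore $t_\xi$ is continuous in $\xi$ and vanishes on $\p\mathcal B$. The map $\xi\mapsto\Xi(t_\xi)$ is then a retraction of $\mathcal B$ onto $\p\mathcal B$, contrary to Brouwer's theorem.

{\bf Step 5: conclusion.} Take $\xi$ with $t_\xi=T^*$. Then $u\le Cr^{-m}$, so $0$ is the only blow-up point. The scales are Lipschitz and $u$ is unbounded, so $\lam_k\to0$. As each $P_j$ with $j\ge2$ lies between two positive constants, all the scales tend to $0$ and $\lam_j=o(\lam_{j-1})$. The Lipschitz bound gives $\lam_1\le C(T^*-t)$.

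By (\ref{inner2}) and (\ref{outer}), $r^m|\phi|\le C(|x|+\lam_1)^{1/2}$ on $\ol\O$. This implies (\ref{tower}), and also $\max_{\ol\O}u(\cdot,t)\sim((N-2)/\lam_k)^m$. Lemma \ref{Lemma, rates} and (\ref{inner}) now give (\ref{rates}) and (\ref{Mrate}).
\end{proof}

\section{Classification in the axially symmetric case}\label{Sec, class}
In this section the hypotheses of Theorem \ref{Thm2} hold, and constants may depend on $u$. Thus $m>2$ and $\nu\ge1$. By symmetry, $\Pi$ is a multiple of the identity at a pole, so $\iota=1$ exactly when $H=0$.

\subsection{Proof of Theorem \ref{Thm2}}
We use the following qualitative description, which is proved in the next subsection.

\begin{lemma}\label{Lemma, resolution}
The function $(T^*-t)^{m/2}u$ is bounded outside every neighborhood of the poles. If it is unbounded near a pole, then $u$ forms a tower of finite height there, with scales satisfying (\ref{orth}).
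\end{lemma}

\begin{proof}[{\bf Proof of Theorem \ref{Thm2}}]
It remains to show that a tower at a pole has $H<0$ and satisfies (\ref{rates}). Fix a small $\delta$ and let $\varrho=\sqrt{\delta(T^*-t)}$. For $|x|\le\varrho$, (\ref{tower}) gives $r^m|\phi|\le o(1)+C\delta^{m/2}$. Since $m>2$, the decomposition is $\delta$-admissible on some interval $[t_0,T^*)$. Define
\[\mathcal U(t)=\max\Big\{\frac{\ell_1}{T^*-t},\ P_2,\dots,P_k,\ |\beta_1|,\dots,|\beta_k|\Big\},\qquad \ol a(t)=\max\Big\{a_0,\ \max_{[t_0,t]}\frac{\mathcal U}{\ell_1^\iota}\Big\}.\]
Here $a_0\ge1+8\kappa|H|$ is chosen so large that, at time $t_0$, we have $\mathcal U<a_0\ell_1^\iota$ and $r^m|\phi|\le a_0\lam_1^\iota W$.

Lemma \ref{Lemma, remainder} applies on $[t_0,t]$ with $a=2\ol a(t)$. Indeed, (\ref{close}) gives $p_j,|\beta_j|\le A$ and $\lam_1\le A\,(T^*-s)$ for $s\in[t_0,t]$. The last inequality implies $AW(\varrho,s)\ge A\varrho^2/\lam_1\ge\delta$. Hence the reduced equations hold at time $t$ with errors $o_\delta(1)\,\ol a\,\ell_1^\iota$.

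We claim that
\be\label{U bd}
\mathcal U<a_0\ell_1^\iota\quad\text{on }[t_0,T^*).\ee
Call $t$ a \emph{record time} if $\mathcal U=\ol a\,\ell_1^\iota$ at $t$. At such a time, let $Q$ be any entry that attains the maximum in $\mathcal U$. There are three possibilities.
\begin{itemize}
\item If $Q=\ell_1/(T^*-t)$, then $|\dot\ell_1|\le Q/4$ by (\ref{law l}). So $\dot Q\ge\frac34Q^2/\ell_1$, and $\ell_1Q\le2\delta^3$.
\item If $Q=P_j$, then (\ref{law P}) gives $\dot Q\ge Q^2/\ell_j$.
\item If $Q=|\beta_j|$, then (\ref{law b}) and (\ref{close}) give $\dot Q\ge\omega Q/(2\lam_j^2)\ge Q^2/\ell_j$.
\end{itemize}
In each case, the relevant index $j$ satisfies $\ell_jQ=o_\delta(1)$ and $\ell_j\le\ell_1\le Q\,(T^*-t)$. Therefore
\be\label{growth}
\dot Q\ge\frac{3Q^2}{4\ell_j}\ge\max\Big\{Q^3,\ \frac{3Q}{4(T^*-t)}\Big\}.\ee
If $\iota=1$, then $H=0$ and $|\dot\ell_1|=o_\delta(1)Q$. So, for either value of $\iota$, the quotient $Q/\ell_1^\iota$ has a positive derivative. All such entries $Q$ are $C^1$, hence the times slightly after a record time are record times. The set of record times is also closed.

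If (\ref{U bd}) fails, it follows that all times close to $T^*$ are record times. Then the locally Lipschitz function $\mathcal U$ satisfies $\dot{\mathcal U}\ge\mathcal U^3$ and $\dot{\mathcal U}\ge\frac34\,\mathcal U/(T^*-t)$ almost everywhere, by (\ref{growth}). Since $\mathcal U$ is finite before $T^*$, the first inequality gives $\mathcal U\le(T^*-t)^{-1/2}$. The second gives $\mathcal U\ge c(T^*-t)^{-3/4}$. This contradiction proves (\ref{U bd}).

If $H=0$, then (\ref{U bd}) says that $1/(T^*-t)$ is bounded, which is false. So $H\ne0$ and $\iota=0$. Now $p_j\le2a_0$, and Lemma \ref{Lemma, remainder} gives $r^m|\phi|\le2Ka_0W$ for $|x|\le\varrho$, up to time $T^*$. Lemma \ref{Lemma, rates} yields $H<0$ and (\ref{rates}).

Finally, by (\ref{tower}), the maximum of $u$ near this pole is asymptotic to $((N-2)/\lam_k)^m$. Taking the largest contribution among the poles gives (\ref{Mrate}).
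\end{proof}

\subsection{Decomposition into bubbles}
We prove Lemma \ref{Lemma, resolution} through two technical results. Let $\mathfrak d(x,t)$ be the smaller of $\sqrt{T^*-t}$ and the distance from $x$ to the set of poles.

\begin{lemma}\label{Lemma, universal}
For $t\ge T^*/2$, we have $u+\mathfrak d|\nabla u|+\mathfrak d^2|u_t|\le C\mathfrak d^{-m}$ on $\ol\O$.
\end{lemma}
\begin{proof}
The function $\Psi=(T^*-t)^{-m/2}+\sum_{z\text{ pole}}|x-z|^{-m}$ is a strict supersolution of the heat equation. Suppose that $G(t)=\max_{\ol\O\times[0,t]}u/\Psi$ is unbounded. Then for each $i$ there is a time $t_i$ such that $\theta_i=i\,G(t_i)^{-2/m}<1/i$ and
\[G\big(t_i+\theta_i(T^*-t_i)\big)\le2G(t_i).\]
Otherwise we could iterate the step $t\mapsto t+iG(t)^{-2/m}(T^*-t)$ from a late time. Since $G$ would double at each step, these times would converge to a time before $T^*$, which is impossible.

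By the maximum principle, $G(t_i)$ is attained at some $(x_i,s_i)$ with $x_i\in\p\O$ and $s_i\le t_i$. Let $\mu_i=u(x_i,s_i)^{-1/m}$. Then $\mu_i\le G(t_i)^{-1/m}\mathfrak d(x_i,s_i)$, and so $s_i+i\mu_i^2\le t_i+\theta_i(T^*-t_i)$. Hence a subsequence of $\mu_i^mu(x_i+\mu_iy,s_i+\mu_i^2\tau)$ converges to a solution in a half space, defined for all $\tau\in\R$. It takes values in $[0,2]$ and equals $1$ at the origin. By the strong maximum principle and uniqueness, it is positive.

The distance from $x_i$ to the axis is much larger than $\mu_i$. So the limit is independent of $N-2$ tangential variables. But the heat equation in a half plane with $\p_nv=v^q$ has no bounded positive solution defined for all times, for any $q>1$ \cite[Theorem 1]{Qui}. Thus $G$ is bounded. The bounds on the derivatives follow from scaled Schauder estimates.
\end{proof}

Now fix a pole at $0$. For $t_i\to T^*$ and $0<\mu_i\le\sqrt{T^*-t_i}$, put $u_i(y,\tau)=\mu_i^mu(\mu_iy,t_i+\mu_i^2\tau)$. By Lemma \ref{Lemma, universal}, a subsequence converges, together with its derivatives, locally uniformly away from $y=0$.

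\begin{lemma}\label{Lemma, limits}
\begin{itemize}
\item[(a)] If $\mu_i=o(\sqrt{T^*-t_i})$, then the limit is $0$ or a stationary bubble $U_\lam$.
\item[(b)] If $\mu_i=\sqrt{T^*-t_i}$, then the limit $w$ of $u_i(\cdot,0)$ satisfies $w\le C_*$, where $C_*$ does not depend on the sequence.
\end{itemize}
\end{lemma}
\begin{proof}
By (\ref{dissipation}) in the appendix, the limit is stationary in case (a). In case (b), it equals $(1-\tau)^{-m/2}w(y/\sqrt{1-\tau})$, where
\be\label{profile}
\Delta w=\tfrac12\Lambda w\ \text{ in }\HH,\qquad\p_nw=w^q\ \text{ on }\p\HH.\ee
By (\ref{Morrey}), the limit is in $H^1$ near $y=0$ in both cases. It is therefore a weak solution across $0$, and it is smooth by the regularity theorem for critical Neumann problems \cite{Che}. Now (a) follows from (F1).

For (b), note that the set of all limits $w$ is compact in $C_{loc}(\ol\HH\setminus\{0\})$. Let $\sigma=9/4$, so that $2<\sigma<m$. We decrease $\delta_*$ so that $\p_nh_{\pm\sigma}>\delta_*^{1/m}h_{\pm\sigma}/|y|$ on $\p\H\!\!\!\phantom{H}$\hspace{-0.6em}$\HH$. By Lemmas \ref{Lemma, small} and \ref{Lemma, universal}, it suffices to find one ball about $0$ in which $|y|^mw\le\delta_*$ for every limit $w$.

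If there is no such ball, we can find limits $w_i\to w$ which violate this inequality at points tending to $0$. Choose a small $r_1$ with $|y|^mw\le\delta_*/2$ for $|y|\le r_1$. Let $\rho_i$ be the largest radius below $r_1$ at which $\max_{|y|=\rho_i}|y|^mw_i=\delta_*$. Then $\rho_i\to0$. By a diagonal argument and (a), a subsequence of $\rho_i^mw_i(\rho_i\,\cdot)$ converges to a bubble away from $0$. Hence
\[\int_{\HH\cap B_{\rho_i}}(\Lambda w_i)^2\ge c\rho_i^2.\]

For small $r_1$, the function $h=\rho_i^\sigma h_{-\sigma}+r_1^{-\sigma}h_\sigma$ satisfies $-\Delta h+\frac12\Lambda h>0$ and $\p_nh>w_i^{q-1}h$ in $\{\rho_i\le|y|\le r_1\}$. The maximum principle for $w_i/h$ gives $w_i\le Ch$ there. With gradient estimates, this gives
\[|y|^mw_i+|y|^{m+1}|\nabla w_i|\le C\rho_i^{\sigma/2}\quad\text{on }\Sigma=\HH\cap\{|y|=\sqrt{\rho_i}\}.\]
Multiplying (\ref{profile}) by $\Lambda w_i$, we obtain the Pohozaev identity
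\[\frac12\int_{\HH\cap B_{\sqrt{\rho_i}}}(\Lambda w_i)^2=\int_\Sigma\Big(\Lambda w_i\,\p_{|y|}w_i-\frac{|y|}2|\nabla w_i|^2\Big)+\frac{\sqrt{\rho_i}}{q+1}\int_{\p\Sigma}w_i^{q+1}.\]
The right side is at most $C\rho_i^\sigma$. So $\rho_i^2\le C\rho_i^\sigma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lemma, resolution}]
The first assertion is contained in Lemma \ref{Lemma, universal}. For the second, let $f(\rho,t)=\rho^mu(\rho e_N,t)$. For the bubble $U_\lam$, this function has exactly one critical point. It is a nondegenerate maximum at $\rho=\lam$, with value $f_0=((N-2)/4)^m$.

Choose $\eta\in(0,1)$ with $C_*\eta^m<f_0/4$. Call $\rho$ a \emph{peak} at time $t$ if
\[\p_\rho f(\rho,t)=0,\qquad f(\rho,t)\ge f_0/2,\qquad \rho\le\eta\sqrt{T^*-t}.\]
By Lemma \ref{Lemma, limits}(b), peaks are $o(\sqrt{T^*-t})$. By Lemma \ref{Lemma, limits}(a), if $\mu_i$ is a peak at time $t_i\to T^*$, then $u_i\to U$. So for $t$ near $T^*$, every peak is nondegenerate and satisfies both inequalities strictly. Peaks are also bounded below on compact time intervals. By the implicit function theorem, they form a fixed finite number $k\ge0$ of curves $\lam_1(t)>\dots>\lam_k(t)$. Since $U$ has only one peak, $\lam_j=o(\lam_{j-1})$.

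We claim that, near $0$ and as $t\to T^*$,
\be\label{weak tower}
\Big|u-\sum_jU_{\lam_j}\Big|\le o(1)|x|^{-m}+C(T^*-t)^{-m/2}.\ee
It suffices to check this along subsequences of an arbitrary sequence $(x_i,t_i)$. If $|x_i|/\sqrt{T^*-t_i}$ is bounded below, it follows from Lemmas \ref{Lemma, universal} and \ref{Lemma, limits}(b). If this ratio tends to $0$, apply Lemma \ref{Lemma, limits}(a) with $\mu_i=|x_i|$. The limit is $U_\lam$ exactly when $\lam_j(t_i)/\mu_i\to\lam$ for some $j$. So $u$ and $\sum U_{\lam_j}$ have the same rescaled limit, which proves (\ref{weak tower}).

If $k=0$, then (\ref{weak tower}) allows us to apply Lemma \ref{Lemma, small} with $\rho$ a small multiple of $\sqrt{T^*-t}$. Together with Lemma \ref{Lemma, universal}, this bounds $(T^*-t)^{m/2}u$ near the pole.

If $k\ge1$, take $\mu_i=\lam_k(t_i)$. The convergence $u_i\to U$ is locally uniform in $\tau$, so $\lam_k(t_i+\mu_i^2\tau)/\mu_i\to1$ uniformly for $\tau\in[-1,0]$. By (\ref{weak tower}), $|y|^mu_i\le\delta_*$ on a fixed small cylinder. Lemma \ref{Lemma, small} and H\"older estimates show that $u_i(\cdot,0)\to U$ uniformly near $y=0$ as well. This improves (\ref{weak tower}) to (\ref{tower}). Finally, (\ref{orth}) is achieved by multiplying the scales by factors $1+o(1)$, which preserves (\ref{tower}).
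\end{proof}

\appendix
\section{Weighted energy estimates at a pole}
We adapt the energy of \cite{GK} to a curved boundary. The only result from Section \ref{Sec, class} used here is Lemma \ref{Lemma, universal}.

\begin{lemma}
Assume the hypotheses of Theorem \ref{Thm2}, with a pole at $0$. For $t$ close to $T^*$ and $\rho^2\le T^*-t$,
\be\label{Morrey}
\int_{t-\rho^2}^t\int_{\O\cap B_\rho}|\nabla u|^2\le C\rho^2.\ee
Moreover, there is a vector field $X=x+O(|x|^2)$ such that, for every $L$,
\be\label{dissipation}
\lim_{t'\to T^*}\int_{t'}^{T^*}\int_{\O\cap B_{L\sqrt{T^*-t}}}\Big|u_t-\frac{X\cdot\nabla u+mu}{2(T^*-t)}\Big|^2dx\,dt=0.\ee
\end{lemma}
\begin{proof}
For $x$ near $0$, let $\pi(x)$ be the nearest boundary point and $d(x)=|x-\pi(x)|$. Put $f=\frac12(|\pi(x)|^2+d(x)^2)$ and $X=\nabla f$. Then $f$ is smooth, $f=\frac12|x|^2+O(|x|^3)$, and $X\cdot n=0$ on $\p\O$.

Fix a cutoff $\chi_0\ge0$ which equals $1$ near $0$ and has small support. For $T_1\in[3T^*/4,T^*]$ and $T^*/2\le t<T_1$, set
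\[\vartheta=T_1-t,\qquad \mathcal G=\chi_0e^{-f/(2\vartheta)},\qquad v=u_t-\frac{X\cdot\nabla u+mu}{2\vartheta},\qquad \varsigma=\frac{|X|^2-2f}{2\vartheta},\]
\[\mathcal P=\int_\O\Big(|\nabla u|^2+\frac{mu^2}{2\vartheta}\Big)\mathcal G,\qquad E=\frac{\mathcal P}2-\frac1{q+1}\int_{\p\O}u^{q+1}\mathcal G,\qquad I=\frac1{2\vartheta}\int_\O u^2\mathcal G.\]
We differentiate in $t$ and integrate by parts, both in $\O$ and along $\p\O$. By Lemma \ref{Lemma, universal}, the terms containing $\nabla\chi_0$ are $O(e^{-c/\vartheta})$. Up to such terms, the identities $2m+2=N$ and $(q+1)m=N-1$ give
\begin{align*}
2\vartheta\Big(\dot E+\int_\O v^2\mathcal G\Big)={}&\int_\O\Big[(D^2f-\mathrm{Id})(\nabla u,\nabla u)+(N-\Delta f+\varsigma)\Big(\frac{|\nabla u|^2}2+\frac{mu^2}{4\vartheta}\Big)\Big]\mathcal G\\
&-\frac1{q+1}\int_{\p\O}\big(N-1-\operatorname{div}_{\p\O}X+\varsigma\big)u^{q+1}\mathcal G,\\
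\vartheta\dot I={}&\frac{q-1}2\,\mathcal P-(q+1)E+\frac1{4\vartheta}\int_\O(N-\Delta f+\varsigma)u^2\mathcal G.
\end{align*}
All the geometric coefficients on the right are $O(|x|+|x|^3/\vartheta)$. On the support of $\chi_0$ we have $\mathfrak d\ge\min\{|x|,\sqrt\vartheta\}$. So, in the variable $s=-\log\vartheta$, Lemma \ref{Lemma, universal} yields
\[\frac{dE}{ds}=-\vartheta\int_\O v^2\mathcal G+O(e^{-s/2}),\qquad \frac{dI}{ds}=\frac{q-1}2\,\mathcal P-(q+1)E+O(e^{-s/2}),\qquad 0\le I\le C,\]
uniformly in $T_1$.

At $t=T^*/2$, $E$ is bounded uniformly in $T_1$. The first relation therefore gives $E\le C$. Integrating the second over any interval $[s,s+1]$, we get $\int_s^{s+1}\mathcal P\le C$ and $\int_s^{s+1}E\ge-C$. With $T_1=t+\rho^2$, the bound on $\mathcal P$ proves (\ref{Morrey}). With $T_1=T^*$, the lower bound on $E$ and the first relation give $\iint v^2\mathcal G\,dx\,dt<\infty$, which proves (\ref{dissipation}).
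\end{proof}

\end{document}
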